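\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{mylemma}{Lemma}[section]
\newtheorem{mytheorem}{Theorem}[section]
\newtheorem{mycor}{Corollary}[section]
\newtheorem{myremark}{Remark}[section]
\newtheorem{mydef}{Definition}[section]
\def\bi{{\bf i}}
\def\eps{\varepsilon}
\def\cE{{\cal E}}
\def\cV{{\cal V}}
\def\cR{{\cal R}}
\def\dist{{\rm dist}}
\def\sinc{{\rm sinc}}

\begin{document}
\title{Mathematical analysis of bouncing ball modes\\ in the Sinai billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that the Sinai billiard, a flat torus with a sound-soft disk
removed, has bouncing ball modes for every lattice and almost every radius that
leaves a corridor open. These eigenfunctions are asymptotic in $L^2$ to explicit
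waves supported in the corridors, so that all of their mass concentrates on a
null set of an ergodic flow. We take as background a torus with a crack hidden
inside the disk. Green's formula on this background expresses the leakage from a
corridor through the normal derivative on the circle. We then show that normal
derivatives belonging to one energy and different radii are almost orthogonal,
which lets us average over the radius. As a result, for every $\sigma>0$ there
are at least $E^{5/8-\sigma}$ bouncing ball modes below any large energy $E$. The
classical square billiard with a central disk is included. For the same radii up
to a null set, the spectral gaps of the corresponding periodic array of disks in
the plane have density zero.
\end{abstract}

\section{Introduction}
The Sinai billiard is a basic model of both classical and quantum chaos
\cite{sin70,ber81,bgs84}. This paper studies those of its eigenfunctions that
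avoid the scatterer. The problem is the following. Let
$\Lambda\subset\mathbb R^2$ be a lattice of covolume one, and let $2r_*$ be the
length of its shortest nonzero vector. For $0<r<r_*$, let $D_r$ be the disk of
radius $r$ about the origin and let
$\Omega_r=(\mathbb R^2/\Lambda)\setminus\overline{D_r}$. We consider
\begin{align}
\Delta\psi+\lambda\psi&=0\quad{\rm on}\quad\Omega_r,\\
\psi&=0\quad{\rm on}\quad\partial D_r,
\end{align}
where $\psi(z+v)=e^{\bi\theta\cdot v}\psi(z)$ for $v\in\Lambda$, and we denote the
associated self-adjoint operator by $H_{r,\theta}$. The billiard itself is the
case $\theta=0$. Other values of $\theta\in\mathbb R^2$ give the Bloch waves of the
periodic array of disks.

To a primitive vector $v\in\Lambda$ we attach the coordinates
$x=z\cdot v^\perp/|v|$ and $y=z\cdot v/|v|$. The lattice lies on the lines
$x\in|v|^{-1}\mathbb Z$. If $w_v=|v|^{-1}-2r$ is positive, the \emph{corridor}
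$r<x<r+w_v$ meets no disk and is filled with closed orbits of length $|v|$. Given
a wavenumber $k>0$, we call $v$ \emph{tuned} if
$k|v|-\theta\cdot v\in2\pi\mathbb Z$. For a tuned $v$ with $w_v>0$ and an integer
$m\ge1$, set
\begin{equation}\label{eq:Phi}
\Phi_v=\Big(\frac{2}{|v|w_v}\Big)^{1/2}\sin\frac{m\pi(x-r)}{w_v}\;e^{\bi ky}
\end{equation}
in the corridor, and $\Phi_v=0$ on the rest of the torus. The billiard flow is
ergodic \cite{sin70}, so almost all eigenfunctions of $H_{r,0}$ equidistribute
\cite{zelzwo96}. The question is whether there are nevertheless eigenfunctions
of arbitrarily high energy that look like (\ref{eq:Phi}). These are the bouncing
ball modes.

Earlier work on this question, and on its analogue for the stadium, is of three
kinds. The first is heuristic and numerical, and goes back to O'Connor and Heller
\cite{ocohel88}. B\"acker, Schubert and Stifter \cite{bss97} predicted from an
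adiabatic approximation that the number of such modes grows like a power of the
energy, with an exponent between $1/2$ and $1$. L\"ock, B\"acker and Ketzmerick
\cite{lbk12} included the coupling to chaotic states and arrived at the exponent
$5/8$ for the cosine billiard. For polygons, Bogomolny and Schmit \cite{bogsch04}
explained the confinement by strong diffraction at the edge of a channel, as in
Weinstein's theory of open resonators \cite{wei69}. The second kind limits
concentration. Burq and Zworski \cite{burzwo04,burzwo05} showed that
eigenfunctions keep a positive part of their mass in every neighborhood of the
obstacle, or of the wings of the stadium.

The third kind proves concentration by varying the domain. Hassell \cite{has10}
showed that almost every stadium has a semiclassical measure with positive mass
on the bouncing ball orbits. His appendix with Hillairet disproves quantum unique
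ergodicity for partially rectangular domains, among them Sinai billiards, for
almost every length of the rectangle. Li and Liu \cite{liliu26} obtained scarring
in physical space for almost every stadium. The closest work is by Li and Zworski
\cite{lizwo26}, who name the existence problem for both the Bunimovich and the
Sinai billiard. They prove that, for almost every horizontal stretching of a
stadium, a sequence of eigenfunctions concentrates in the rectangle. Stretching,
however, turns a disk into an ellipse, and lengthening a rectangle changes the
lattice. For a disk in a given lattice the only parameter is the radius. To our
knowledge, the existence of bouncing ball modes has remained open there, even for
the square lattice.

Our use of a crack echoes an idea of Lu \cite{lu20}, who studied scattering by a step. Rather
than the step, he used as background a larger domain with a crack. There the
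Fourier transform along the crack leads to a Wiener--Hopf equation with kernel
$1-e^{2\bi\mu h}$, and Green's formula carries the result back to the true
domain. Likewise, we do not regard the corridor as the background. We fill in the
disk and leave only a crack inside it. The same kernel appears, with $|v|$ in
place of $2h$. A solution accurate to high order in $1/k$ is enough for us, so
Taylor expansion of the kernel replaces its factorization. In this way the
coupling of (\ref{eq:Phi}) to any eigenfunction becomes a small linear functional
of the normal derivative on $\partial D_r$. We average such functionals over $r$,
using Hadamard's formula as Hassell did, together with an exact orthogonality
relation between different radii.

The outcome is as follows. For every lattice and almost every radius, almost all
waves (\ref{eq:Phi}) with $\theta=0$ and $m\le k^{1/4-\sigma}$ are asymptotic to
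true eigenfunctions, up to mixing between corridors of equal length
(Theorem~\ref{thm:modes}). This gives existence, and a lower bound with exponent
$5/8$ for the counting function. For the square lattice, symmetry singles out
individual eigenfunctions (Corollary~\ref{cor:square}). Our estimates are uniform
in $\theta$, and they also show that the spectrum of the periodic array has
density one (Theorem~\ref{thm:bands}). This is a weak form of the
Bethe--Sommerfeld property. The full property is known for smooth periodic
potentials \cite{par08,kuc16}, by perturbation arguments that do not apply to
obstacles.

Section 2 expresses the relevant parts of an eigenfunction through its normal
derivative. Section 3 averages over the radius, and Section 4 proves the main
results. Section 5 concludes, and an appendix contains two estimates for the
radial equation.

\subsection{Some notations}
We fix a primitive $v_0\in\Lambda$ and put $\ell=|v_0|$ and
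$r_\sharp=\min(r_*,1/(2\ell))$. We also fix $\eps\in(0,1/32)$ and a compact
interval $J\subset(0,r_\sharp)$ containing none of the numbers $1/(2|v|)$,
$0\ne v\in\Lambda$. Always $r\in J$ and $k$ is large. Constants in $\lesssim$ and
${\cal O}$ depend only on $\Lambda,v_0,\eps,J$ and on orders of differentiation.
We write
\[
\delta=k^{-1/2+\eps},\qquad h=k^{-3/4-\eps},\qquad d=k^{-8\eps},\qquad
\cE=[k^2-k^{1/2},k^2+k^{1/2}].
\]
Norms and inner products are those of $L^2$ on the torus or on the unit circle
$S^1$. The coefficients of $\phi\in L^2(S^1)$ in the basis
$(2\pi)^{-1/2}e^{\bi l\alpha}$ are $\phi_l$.

Eigenfunctions are normalized and extended by zero into the disk. An
\emph{eigenpair} $(\lambda,\psi)$ of $H_{r,\theta}$ always has $\lambda\in\cE$. By
comparison with the torus, there are ${\cal O}(k^2)$ eigenvalues below $2k^2$. In
polar coordinates $(s,\alpha)$ we put
\[
\gamma_ru=\sqrt r\,u(r,\cdot),\qquad g=\sqrt r\,\partial_s\psi(r+,\cdot).
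\]
Elliptic regularity gives $\|g\|\lesssim k^2$. For a $\theta$-quasi-periodic $u$
that is continuous and piecewise smooth on $\overline{\Omega_r}$, Green's formula
reads
\begin{equation}\label{eq:green}
(\psi,(\Delta+\lambda)u)=(g,\gamma_ru),
\end{equation}
where $\Delta u$ is taken in the sense of distributions in $\Omega_r$.

The dual lattice is $\Lambda^*=2\pi\Lambda^\perp$, and
$\psi=\sum_{p\in\theta+\Lambda^*}\hat\psi(p)e^{\bi p\cdot z}$. For a tuned $v$ we
define
\[
a_v(x)=\frac1{|v|}\int_0^{|v|}\psi\,e^{-\bi ky}dy,\qquad
\psi_v=a_v(x)e^{\bi ky}.
\]
Thus $\psi_v$ is the part of $\psi$ with frequencies on the line
$p\cdot v=k|v|$, and $|a_v|$ has period $1/|v|$.

Finally, fix $\eta\in C^\infty_{\rm comp}(D_{\min J})$ with $\int\eta=1$, and let
$\check\eta(q)=\int\eta\,e^{\bi q\cdot z}dz$. Choose $B\ge2\pi\ell$ such that
\begin{equation}\label{eq:B}
\sum_{q\in\Lambda^*,\,|q|>B}|\check\eta(q)|\le\frac12 .
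\end{equation}
Let $\cV$ be the finite set of primitive $v\in\Lambda$ with $2\pi|v|\le B$.

\section{Representation formulas on a cracked torus}
In this section $r$ is arbitrary in $J$. We show that every part of $\psi$ which
is absent from a bouncing ball mode is controlled by linear functionals of $g$.

\subsection{The tuned components}
We first treat $a_v(x)$ for $|x|\le r$, that is, along closed lines which meet
the disk.

\begin{mylemma}\label{lem:crack}
Let $v\in\cV$ be tuned and let $-1\le t\le1$. There is
$\phi=\phi(r,\lambda)\in L^2(S^1)$, Lipschitz in $r$ and continuous in $\lambda$,
such that every eigenpair satisfies
\begin{equation}\label{eq:rep}
a_v(tr)=(g,\phi(r,\lambda))+{\cal O}(k^{-10}),
\qquad \|\phi\|+k^{-1}\|\partial_r\phi\|\lesssim\delta^{5/4},
\end{equation}
uniformly in $t$. If $t=\pm1$ and $w_v>0$, then moreover, for every $N$,
\begin{equation}\label{eq:edge}
h\|\partial_r\phi\|\lesssim\delta^{5/4},\qquad
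\sum_l(|l|-kr)^{2N}|\phi_l|^2\lesssim(k\delta)^{2N}.
\end{equation}
\end{mylemma}
\begin{proof}
Put $X=tr-x$ if $t\ge0$, and $X=x-tr$ if $t<0$. The crack is the segment
$\{\delta\le X\le2\delta,\ y=0\}$, which lies in the open disk $D_r$. Let
$\kappa^2=\lambda-k^2$ and $A=\partial_X^2+\kappa^2$. Take a smooth $\chi$ with
$\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and set
\[
b(X)=\chi(X/\delta)\,\frac{\sin\kappa X}{\kappa},\qquad X\ge0.
\]
This depends only on $\kappa^2$. Since $|\kappa|\delta\le1$, we have
$|\partial_X^iA^jb|\lesssim\delta^{1-i-2j}$. For $j\ge1$, $A^jb$ is supported in
$[\delta,2\delta]$.

Formally, $e^{\bi y\mu}b$ with $\mu=\sqrt{k^2+A}$ solves the Helmholtz equation.
Its jump after one period is $(1-e^{\bi|v|(\mu-k)})b$, and the Wiener--Hopf
condition asks that this jump be supported on the crack. The kernel vanishes at
$A=0$, so each of its Taylor polynomials meets the condition. We therefore expand
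\[
\exp\big(\bi y(\sqrt{k^2+k\zeta}-k)\big)=\sum_{j\ge0}c_j(y)\zeta^j .
\]
By Cauchy's estimate on $|\zeta|=1$, each $c_j$ and its derivatives are bounded
on $[0,|v|]$, uniformly in $k$. Also $c_0=1$ and $c_j''+2\bi kc_j'=-kc_{j-1}$. On
the cell $-\delta<X<|v|^{-1}-\delta$, $0<y<|v|$, define
\[
u=e^{\bi ky}\sum_{j=0}^{N_0}c_j(y)k^{-j}A^jb(X)\quad(X\ge0),\qquad
u=0\quad(X<0),
\]
and extend $u$ quasi-periodically. As $v$ is tuned, the term $j=0$ matches
smoothly across $y=|v|$. The other terms jump only on the crack. Off the crack
the sum telescopes, and
\[
(\Delta+\lambda)u=e^{\bi ky}\,\boldsymbol\delta_{\{X=0\}}
+e^{\bi ky}c_{N_0}k^{-N_0}A^{N_0+1}b ,
\]
where $\boldsymbol\delta_{\{X=0\}}$ is the line measure. Since
$k\delta^2=k^{2\eps}$, the last term is ${\cal O}(k^{-10})$ for a large
$N_0=N_0(\eps)$. Now (\ref{eq:green}) gives the first part of (\ref{eq:rep}) with
$\phi=\gamma_ru/|v|$.

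We have $|u|\lesssim\delta$ and $|\nabla u|\lesssim k\delta$ off the crack, and
$u$ depends on $r$ only through a translation in $x$. The circle avoids the
crack. It meets boundedly many translates of the strip $0\le X\le2\delta$, each in
a set of length ${\cal O}(\delta^{1/2})$. This proves the second part of
(\ref{eq:rep}).

Now let $t=1$ and $w_v>0$; the case $t=-1$ is symmetric. Only one strip meets the
circle. Measuring $\alpha$ from the point of tangency, we have
$X=r(1-\cos\alpha)$ and $y=r\sin\alpha$. Hence
$\phi=e^{\bi kr\sin\alpha}f(r,\alpha)$, where $f$ is smooth, is supported in
$|\alpha|\lesssim\delta^{1/2}$, and satisfies
\[
|\partial_\alpha^jf|\lesssim\delta^{1-j/2},\qquad|\partial_rf|\lesssim\delta .
\]
So $|\partial_r\phi|\lesssim k\delta^{3/2}$, and $hk\delta^{1/2}\le1$ gives the
first bound in (\ref{eq:edge}). On the support of $f$, the $j$-th derivative of
$kr(\sin\alpha-\alpha)$ is ${\cal O}((k\delta)^j)$ for $j\ge1$. Also
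$\delta^{-1/2}\le k\delta$. Therefore
$\|(-\bi\partial_\alpha-kr)^N\phi\|\lesssim(k\delta)^N$, which gives the second
bound.
\end{proof}

\subsection{The remaining frequencies}
We must exclude directions that are nearly, but not exactly, tuned.

\begin{mydef}
The pair $(k,\theta)$ is admissible if every $v\in\cV$ is either tuned or
satisfies $\dist(k|v|-\theta\cdot v,2\pi\mathbb Z)\ge k^{-\eps}$.
\end{mydef}

The Green function of the torus has small denominators $|p|^2-\lambda$. We remove
them by using once more that $\psi$ vanishes in the disk. The argument is of the
kind introduced by Kahane \cite{kah62} and applied to tori by Jaffard
\cite{jaf90}.

\begin{mylemma}\label{lem:rest}
Let $(k,\theta)$ be admissible. There are weights $\omega_p(\lambda)\ge0$, for
$p\in\theta+\Lambda^*$ and $\lambda\in\cE$, independent of $r$, with
\begin{equation}\label{eq:weights}
\sum_p(k+|p|)\,\omega_p(\lambda)\lesssim k^{\eps},\qquad
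\sum_p\sup_{\cE}\omega_p\lesssim k^2,
\end{equation}
such that every eigenpair satisfies
\begin{equation}\label{eq:rest}
\Big\|\psi-\sum_{v\in\cV\ {\rm tuned}}\psi_v\Big\|^2\lesssim
\sum_p\omega_p(\lambda)\,|(g,\gamma_re^{\bi p\cdot z})|^2+k^{-10}.
\end{equation}
\end{mylemma}
\begin{proof}
Let $(\xi_v,\tau_v)$ be the components of $p$ in the coordinates attached to $v$.
The frequencies lie on the lines
$\tau_v\in(\theta\cdot v+2\pi\mathbb Z)/|v|$, and on each line $\xi_v$ runs
through a progression of step $2\pi|v|$. Admissibility, applied to $v$ and $-v$,
shows that on each line
\begin{equation}\label{eq:lines}
\tau_v=\pm k\qquad{\rm or}\qquad|\tau_v^2-\lambda|\gtrsim k^{1-\eps}.
\end{equation}
Let $\rho(p)=\min_{v\in\cV}|\xi_v|$, and let $2c_*$ be the length of the shortest
nonzero vector of $\Lambda^*$. Define
\begin{align*}
\Theta&=\{p:\ \tau_v=k\ {\rm and}\ |\xi_v|\le k^{1/3}\ {\rm for\ some}\ v\in\cV\},\\
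\cR&=\{p\notin\Theta:\ \big||p|^2-\lambda\big|\le c_*\rho(p)\},
\end{align*}
and let ${\cal N}$ consist of all other frequencies. Put $\omega_p=0$ on $\Theta$
and $\omega_p=(||p|^2-\lambda|+\rho(p))^{-2}$ elsewhere. Each point of $\Theta$
lies on exactly one of the lines $\tau_v=k$. So the left side of (\ref{eq:rest})
is ${\cal O}(\|\hat\psi\|^2_{\ell^2(\cR\cup{\cal N})})$.

(1). By (\ref{eq:green}),
$(\lambda-|p|^2)\hat\psi(p)=(g,\gamma_re^{\bi p\cdot z})$. Hence
$\|\hat\psi\|^2_{\ell^2({\cal N})}$ is bounded by the right side of
(\ref{eq:rest}).

(2). Let $p\in\cR$. We claim that $\rho(p)\ge k^{2/5}$. Otherwise
$|\xi_v|=\rho(p)<k^{2/5}$ for some $v$, so that
$|\tau_v^2-\lambda|\lesssim k^{4/5}$, and $\tau_v=\pm k$ by (\ref{eq:lines}). Then
$\xi_v^2\le k^{1/2}+c_*|\xi_v|$, which puts $p$ in $\Theta$, a contradiction. As
$\rho$ is Lipschitz, it follows that $\dist(\cR,\Theta)\gtrsim k^{2/5}$.

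Next let $q\in\Lambda^*$ with $0<|q|\le B$. Then $q$ is orthogonal to some
$v\in\cV$, so $|p\cdot q|\ge2c_*\rho(p)$ and
\[
\big||p+q|^2-\lambda\big|\ge3c_*\rho(p)-B^2>c_*\rho(p+q).
\]
Thus $p+q\notin\cR$. Since $\eta\psi=0$, we have
$\hat\psi(p)=-\sum_{q\ne0}\check\eta(q)\hat\psi(p+q)$. Young's inequality,
(\ref{eq:B}) and the rapid decay of $\check\eta$ give
\[
\|\hat\psi\|_{\ell^2(\cR)}\le\tfrac12\|\hat\psi\|_{\ell^2(\cR)}
+C\|\hat\psi\|_{\ell^2({\cal N})}+Ck^{-5}.
\]
This proves (\ref{eq:rest}).

(3). For $|p|\ge2k$ we have $\omega_p\lesssim|p|^{-4}$, which is enough for both
sums in (\ref{eq:weights}). For the other $p\notin\Theta$ we use
\[
\omega_p\le\sum_{v\in\cV}\big(|\xi_v^2+\tau_v^2-\lambda|+|\xi_v|\big)^{-2}
\]
and sum each term line by line. On the lines $\tau_v=\pm k$ only
$|\xi_v|>k^{1/3}$ occurs, and the sum is ${\cal O}(k^{-1})$. Any other line
contributes ${\cal O}(|\tau_v^2-\lambda|^{-1})$. By (\ref{eq:lines}) these
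contributions add up to ${\cal O}(k^{\eps-1}+k^{-1}\log k)$. This proves the first
bound in (\ref{eq:weights}). In particular $\omega_p\lesssim1$, which gives the
second.
\end{proof}

\section{Averaging over the radius}
Fix $\theta$. By analytic perturbation theory \cite[Ch.~VII]{kat76}, the
eigenvalues $\lambda_j(r)$ of $H_{r,\theta}$ and an orthonormal basis of
eigenfunctions $\psi_j(r)$ can be chosen analytic in $r\in J$. The derivative
$u=\partial_r\psi_i$ satisfies $(\Delta+\lambda_i)u=-\lambda_i'\psi_i$ and
$\gamma_ru=-g_i$. Hence (\ref{eq:green}) yields Hadamard's formula in the form
\begin{equation}\label{eq:had}
\lambda_j'=\|g_j\|^2,\qquad
(g_i,g_j)=0\quad{\rm if}\ i\ne j\ {\rm and}\ \lambda_i(r)=\lambda_j(r).
\end{equation}
So each branch is constant or strictly increasing, and only ${\cal O}(k^2)$
branches meet $\cE$.

In this section $I\subset J$ is an interval with $h/2\le|I|\le h$ and right
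endpoint $r_I$. We let $P_I$ be the projection of $L^2(S^1)$ onto the modes
$|l|\ge kr_I-k^{1/2+3\eps/2}$, which graze the circle or are evanescent on it.

\subsection{Almost orthogonality of the normal derivatives}
Fix $\lambda\in\cE$. We keep those indices $j$ for which there is $r_j\in I$ with
$\lambda_j(r_j)=\lambda$ and $\|g_j(r_j)\|>k^{-6}$. Such an $r_j$ is unique, and we
put $G_j=g_j(r_j)/\|g_j(r_j)\|$. The next lemma is a relative of the
quasi-orthogonality of boundary data on a fixed domain, due to Vergini and
Saraceno \cite{versar95} and Barnett \cite{bar06}. Here the energy is fixed and
the domain varies. The gain in part (ii) produces the exponent $5/8$.

\begin{mylemma}\label{lem:bessel}
There is $c_1\in(0,1)$ such that, for all $\phi\in L^2(S^1)$,
\begin{itemize}
\item[(i)] $\sum_{r_j\in I'}|(G_j,\phi)|^2\lesssim\|\phi\|^2$ for every interval
$I'\subset I$ with $|I'|\le c_1/k$;
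\item[(ii)] $\sum_{r_j\in I}|(G_j,P_I\phi)|^2\lesssim\|\phi\|^2$.
\end{itemize}
\end{mylemma}
\begin{proof}
(1). \emph{An exact identity.} Let $Q_l(s)=\lambda-(l^2-\frac14)/s^2$. Let
$W_l(\cdot,t)$ solve $W''+Q_lW=0$ with $W(t)=0$ and $W'(t)=1$, and put
\[
K_l(s,t)=\frac{W_l(s,t)}{s-t},\qquad K_l(t,t)=1.
\]
The Wronskian is constant, so $W_l$ is antisymmetric and $K_l$ is symmetric. On
$r_j<s<r_*$, the $l$-th angular coefficient of $\sqrt s\,\psi_j$ is
$f_{j,l}=g_{j,l}W_l(\cdot,r_j)$, and $\sum_l\|f_{j,l}\|^2_{L^2(r_j,r_*)}\le1$.

If $r_i<r_j$, then $\psi_i$ solves the Helmholtz equation on
$\overline{\Omega_{r_j}}$, and (\ref{eq:green}) gives
$(g_j,\gamma_{r_j}\psi_i)=0$. We divide this by $r_j-r_i$, and use
(\ref{eq:had}) when $r_i=r_j$. For every vector $c=(c_j)$ we obtain
\begin{equation}\label{eq:orth}
|c|^2=\sum_l\sum_{i,j}K_l(r_i,r_j)\,c_iG_{i,l}\,\overline{c_jG_{j,l}} .
\end{equation}

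(2). \emph{Evanescent modes.} Let $S_0=\{l:|l|\le kr_I+k^{1/2}\}$. For
$l\notin S_0$ and $r_i\le r_j$, Lemma~\ref{lem:ode}(b) gives
\[
|g_{i,l}|\le K_l(r_i,r_j)|g_{i,l}|\lesssim e^{-c'k^{1/4}}\|f_{i,l}\|_{L^2(r_i,r_*)}.
\]
There are ${\cal O}(k^2)$ indices, and $\|g_j\|>k^{-6}$. So these modes contribute
$o(1)|c|^2$ both to (\ref{eq:orth}) and to $\|\sum c_jG_j\|^2$.

For $S\subset S_0$ and an interval $I'\subset I$, let $\beta(S,I')<\infty$ be the
best constant in
\[
\sum_{l\in S}\Big|\sum_{r_j\in I'}c_jG_{j,l}\Big|^2\le\beta(S,I')|c|^2 .
\]
By duality, it suffices to bound $\beta(S_0,I')$ for (i) and $\beta(S_1,I)$ for
(ii), where $S_1=\{l\in S_0:|l|\ge kr_I-k^{1/2+3\eps/2}\}$.

(3). \emph{Perturbations of the kernel.} Let $\widetilde{I'}$ be the complex disk
of radius $|I'|$ about the midpoint of $I'$. Suppose that the functions $M_l$ are
holomorphic and bounded by $\nu$ on $\widetilde{I'}\times\widetilde{I''}$. Then
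\begin{equation}\label{eq:schur}
\Big|\sum_{l\in S}\sum_{r_i\in I',\,r_j\in I''}
M_l(r_i,r_j)c_iG_{i,l}\overline{c_jG_{j,l}}\Big|
\le4\nu\sqrt{\beta(S,I')\beta(S,I'')}\;|c_{I'}|\,|c_{I''}|,
\end{equation}
where $c_{I'}$ is the part of $c$ with $r_j\in I'$. Indeed, rescale both intervals
to $[-1,1]$ and expand $M_l$ in monomials $s^at^b$. The coefficients are at most
$\nu2^{-a-b}$. Absorb the powers into $c_i$ and $c_j$, and apply the
Cauchy--Schwarz inequality in $l$ to each monomial.

(4). \emph{Proof of} (i). For $l\in S_0$ we have $|Q_l|+|Q_l'|\lesssim k^2$ in a
complex neighborhood of $J$. Lemma~\ref{lem:ode}(a) with $\xi=0$ gives
$|K_l-1|\lesssim c_1^2$ on $\widetilde{I'}\times\widetilde{I'}$. Take $c=c_{I'}$ in
(\ref{eq:orth}), and use (\ref{eq:schur}) with $M_l=K_l-1$. This gives
\[
\beta(S_0,I')\le1+o(1)+Cc_1^2\,\beta(S_0,I').
\]
We fix $c_1$ so small that $\beta(S_0,I')\le3$.

(5). \emph{Proof of} (ii). For $l\in S_0\setminus S_1$ the number
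$\xi_l^2=Q_l(r_I)$ is positive. The kernel
\[
\sinc(\xi_l(s-t))=\frac12\int_{-1}^1e^{\bi\xi_l(s-t)\tau}d\tau
\]
is positive semidefinite for real $s,t$. By Lemma~\ref{lem:ode}(a), it differs
from $K_l(s,t)$ by ${\cal O}(k^2h^3)$ for all complex $s,t$ within distance $1/k$
of $I$. Split $I$ into ${\cal O}(kh)$ intervals $I'$ of length at most $c_1/k$, and
apply (\ref{eq:schur}) and step (4) to each pair of them. The contribution of
$S_0\setminus S_1$ to (\ref{eq:orth}) is then at least
\[
-Ck^2h^3\Big(\sum_{I'}|c_{I'}|\Big)^2\ge-Ck^3h^4|c|^2=-Ck^{-4\eps}|c|^2.
\]
For $l\in S_1$ we have $|Q_l|\lesssim k^{3/2+3\eps/2}$ on $\widetilde I$. Hence
$|K_l-1|\lesssim k^{-\eps/2}$ on $\widetilde I\times\widetilde I$. Now
(\ref{eq:orth}) and (\ref{eq:schur}) give
\[
\beta(S_1,I)\le1+o(1)+Ck^{-\eps/2}\beta(S_1,I),
\]
so that $\beta(S_1,I)\le2$.
\end{proof}

\subsection{The averaging inequality}
\begin{mylemma}\label{lem:avg}
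Let $F\ge0$ be a bounded Borel function supported in $\cE$. Let
$\phi(r,\lambda)\in L^2(S^1)$ be Lipschitz in $r$ and continuous in $\lambda$,
with $\|\phi\|+L\|\partial_r\phi\|\le1$. Suppose either that $0<L\le1/k$, or that
$L=h$ and $\phi=P_I\phi$. Then
\[
\frac1{|I|}\int_I\sum_jF(\lambda_j(r))\,
\big|\big(g_j(r),\phi(r,\lambda_j(r))\big)\big|^2dr
\lesssim\frac1L\int F(\lambda)\,d\lambda+k^{-10}\sup F .
\]
\end{mylemma}
\begin{proof}
The terms with $\|g_j(r)\|\le k^{-6}$ contribute ${\cal O}(k^{-10}\sup F)$. In the
others we substitute $\lambda=\lambda_j(r)$. By (\ref{eq:had}) they equal
\[
\frac1{|I|}\int F(\lambda)\sum_{r_j\in I}|(G_j,\phi(r_j,\lambda))|^2d\lambda .
\]
In the first case we split $I$ into ${\cal O}(|I|/L)$ intervals $I'$ of length at
most $c_1L$. In the second we take $I'=I$. For a fixed $r'\in I'$ and all
$r_j\in I'$,
\[
|(G_j,\phi(r_j,\lambda))|^2\le2|(G_j,\phi(r',\lambda))|^2
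+2|I'|\int_{I'}|(G_j,\partial_r\phi(r,\lambda))|^2dr .
\]
By Lemma~\ref{lem:bessel}, the sum over $r_j\in I'$ is ${\cal O}(1)$. Summing over
$I'$ finishes the proof.
\end{proof}

\section{Bouncing ball modes and spectral bands}
\subsection{The main estimate}
Suppose that $v_0$ is tuned. For $m\ge1$ put
\[
\kappa_0=m\pi/w_{v_0},\qquad E_0=k^2+\kappa_0^2 .
\]
Let $V$ be the span of the waves $\Phi_v$ in (\ref{eq:Phi}), taken over the tuned
primitive $v$ with $|v|=\ell$, and let $P_V$ be the orthogonal projection onto
$V$. Let $\Pi$ be the spectral projection of $H_{r,\theta}$ onto
$[E_0-d,E_0+d]$. All of these depend on $r$.

\begin{mytheorem}\label{thm:main}
Let $(k,\theta)$ be admissible, let $v_0$ be tuned, and let
$1\le m\le k^{1/4-8\eps}$. Then
\begin{equation}\label{eq:good}
\|\Pi-P_V\|\le k^{-\eps}
\end{equation}
for all $r\in J$ outside a set of measure ${\cal O}(k^{-\eps})$.
\end{mytheorem}
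\begin{proof}
It suffices to show, on each interval $I$ as in Section 3, that the exceptional
set has measure ${\cal O}(k^{-\eps}|I|)$. We write $\langle\cdot\rangle$ for the
mean over $r\in I$. On $I$, $E_0$ differs from $E_I=E_0(r_I)$ by
${\cal O}(m^2h)=o(d)$. Note also that $1\lesssim\kappa_0^2=o(k^{1/2})$.

(1). \emph{$V$ is close to the range of $\Pi$.} If $v$ is tuned and $w_v>0$, then
for any eigenpair
\begin{equation}\label{eq:odea}
a_v''+(\lambda-k^2)a_v=0\qquad{\rm on}\quad(r,r+w_v),
\end{equation}
and $|a_v(r+w_v)|=|a_v(-r)|$. Let $|v|=\ell$. Testing (\ref{eq:odea}) against
$\sin\kappa_0(x-r)$ gives
\[
|\lambda-E_0|\,|(\psi,\Phi_v)|\lesssim m\big(|a_v(r)|+|a_v(-r)|\big).
\]
We represent $a_v(\pm r)$ by Lemma~\ref{lem:crack}. Since $k\delta=k^{1/2+\eps}$,
(\ref{eq:edge}) shows that $\|(1-P_I)\phi\|$ is smaller than any power of $1/k$.
So $\phi$ may be replaced by $P_I\phi$ in (\ref{eq:rep}). Apply
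Lemma~\ref{lem:avg} with $L=h$, and with $F=|\lambda-E_I|^{-2}$ on the part of
$\cE$ where $|\lambda-E_I|>d/2$. We get
\[
\Big\langle\sum_{\lambda_j\in\cE,\ |\lambda_j-E_0|>d}|(\psi_j,\Phi_v)|^2\Big\rangle
\lesssim\frac{m^2\delta^{5/2}}{hd}+k^{-5}\lesssim k^{-4\eps}.
\]
For the eigenvalues outside $\cE$, cut $\Phi_v$ off smoothly at distance
$k^{-1/4}$ from the edges of the corridor. The resulting function
$\widetilde\Phi$ lies in the domain of $H_{r,\theta}$ and satisfies
\[
\|\Phi_v-\widetilde\Phi\|\lesssim mk^{-3/8},\qquad
\|(H_{r,\theta}-E_0)\widetilde\Phi\|\lesssim mk^{1/8}.
\]
Outside $\cE$ we have $|\lambda-E_0|\ge k^{1/2}/2$. So the part of $\Phi_v$ with
spectrum there has norm ${\cal O}(mk^{-3/8})={\cal O}(k^{-1/8})$. Altogether,
\begin{equation}\label{eq:step1}
\big\langle\|(1-\Pi)\Phi_v\|^2\big\rangle\lesssim k^{-4\eps}.
\end{equation}

(2). \emph{The range of $\Pi$ is close to $V$.} If $v\in\cV$, $|v|\ne\ell$ and
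$w_v>0$, then $w_v/w_{v_0}$ has a nonvanishing derivative on $J$. Hence, outside a
subset $Z$ of $J$ of measure ${\cal O}(k^{-\eps})$, uniformly in $m$,
\begin{equation}\label{eq:detune}
|\sin\kappa_0w_v|\ge k^{-\eps}\qquad\hbox{for all such }v.
\end{equation}
We discard $Z$ once for the whole of $J$, and count in each $I$ only the
exceptional radii outside $Z$. For an eigenpair put
\[
q(\psi)=\Big\|\psi-\sum_v\psi_v\Big\|^2+\sum_v\Big(\int_{-1}^1|a_v(tr)|^2dt
+k^{2\eps}|a_v(r)|^2+k^{2\eps}|a_v(-r)|^2\Big),
\]
with both sums over the tuned $v\in\cV$. We claim that
\begin{equation}\label{eq:dist}
\dist(\psi,V)^2\lesssim q(\psi)+d^2\qquad
{\rm if}\ |\lambda-E_0|\le d\ {\rm and}\ r\notin Z.
\end{equation}
The integral in $q$ bounds the part of $\psi_v$ with $|x|\le r$. If $w_v<0$, this
is all of $\psi_v$. If $w_v>0$, then (\ref{eq:odea}) shows that in the corridor
\[
a_v(x)=a_v(r)\cos\kappa(x-r)+C_v\sin\kappa(x-r),\qquad
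\kappa=\sqrt{\lambda-k^2}=\kappa_0+{\cal O}(d).
\]
Here $|C_v|\lesssim1$, because $\|\psi_v\|\le1$ and $\kappa w_v\gtrsim1$. If
$|v|=\ell$, this part of $\psi_v$ is within ${\cal O}(|a_v(r)|+d)$ of a multiple of
$\Phi_v$. If $|v|\ne\ell$, we evaluate at $x=r+w_v$ and use (\ref{eq:detune}) to
find $|C_v|\lesssim k^\eps(|a_v(r)|+|a_v(-r)|)$. This proves (\ref{eq:dist}).

To average $q$, let $F_0$ be the indicator function of $[E_I-2d,E_I+2d]$. For each
term of (\ref{eq:rest}) we use Lemma~\ref{lem:avg} with $F=\omega_pF_0$ and
$L=1/(k+|p|)$, and then sum over $p$ by (\ref{eq:weights}). For $a_v(tr)$ we use
(\ref{eq:rep}) and Lemma~\ref{lem:avg} with $F=F_0$ and $L=1/k$. The result is
\begin{equation}\label{eq:step2}
\Big\langle\sum_{|\lambda_j-E_0|\le d}q(\psi_j)\Big\rangle
\lesssim d\big(k^\eps+k^{1+2\eps}\delta^{5/2}\big)+k^{-5}\lesssim k^{-7\eps}.
\end{equation}

(3). By Markov's inequality, the quantities averaged in (\ref{eq:step1}) and
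(\ref{eq:step2}) are at most $k^{-3\eps}$ outside a subset of $I$ of measure
${\cal O}(k^{-\eps}|I|)$. Let $r$ avoid this subset and $Z$. We have
\begin{equation}\label{eq:freq}
\|(-\bi\nabla-kv/\ell)\Phi_v\|\lesssim m .
\end{equation}
Hence $(\Phi_v,\Phi_{v'})={\cal O}(m/k)$ for $v\ne v'$, and so
$\|(1-\Pi)P_V\|\lesssim k^{-3\eps/2}$. By (\ref{eq:dist}), each of the orthonormal
functions $\psi_j$ in the range of $\Pi$ is within ${\cal O}(k^{-3\eps/2})$ of $V$.
Since $\dim V$ is bounded, there are at most $\dim V$ of them for large $k$.
Therefore $\|(1-P_V)\Pi\|\lesssim k^{-3\eps/2}$ as well, and (\ref{eq:good})
follows.
\end{proof}

\subsection{Periodic eigenfunctions}
Let $\theta=0$ and $k=2\pi n/\ell$ with $n\in\mathbb N$. Then every primitive $v$
with $|v|=\ell$ is tuned. We call $(m,n)$ \emph{good} for the radius $r$ if
(\ref{eq:good}) holds. For a good pair with $k>1$, the operator $H_{r,0}$ has
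exactly $\dim V$ eigenvalues in $[E_0-d,E_0+d]$, counted with multiplicity. Each
of the corresponding normalized eigenfunctions is within $k^{-\eps}$ of $V$.

\begin{mytheorem}\label{thm:modes}
Let $\Lambda$ be any lattice of covolume one, let $v_0\in\Lambda$ be primitive, and
let $0<\eps<1/32$. For almost every $r\in(0,r_\sharp)$ the following hold.
\begin{itemize}
\item[(i)] For each $m\ge1$, the set of $n$ for which $(m,n)$ is good has density
one.
\item[(ii)] Among the pairs with $n\le N$ and $m\le(2\pi n/\ell)^{1/4-8\eps}$, the
proportion of good pairs tends to one as $N\to\infty$.
\item[(iii)] For all large $E$, the good pairs in (ii) account for at least
$cE^{5/8-4\eps}$ distinct eigenvalues of $H_{r,0}$ below $E$, where $c>0$. Every
semiclassical measure of the corresponding eigenfunctions is carried by the closed
orbits of length $\ell$ that do not enter the open disk.
\end{itemize}
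\end{mytheorem}
\begin{proof}
Countably many intervals $J$ cover $(0,r_\sharp)$ up to a countable set, so we
work on one of them. The admissible $n$ have density one. Indeed, if $|v|/\ell$ is
rational, the condition on $v$ holds for all large $n$. If it is irrational, the
condition holds on a set of density one, by the equidistribution of $n|v|/\ell$
modulo one.

For $N=2^i$, consider the pairs in (ii) with $n$ admissible and $N\le n<2N$. Let
$X_i(r)$ be the proportion of them that are not good. Theorem~\ref{thm:main} gives
$\int_JX_i\,dr\lesssim2^{-i\eps}$. Hence $\sum_iX_i<\infty$, and $X_i\to0$, almost
everywhere. This proves (ii). The same argument with $m$ fixed proves (i).

For large $n$, the intervals $[E_0-d,E_0+d]$ of different pairs in (ii) are
disjoint. The number of these pairs with $E_0+d\le E$ is of order
$E^{(5/4-8\eps)/2}$, which gives the count in (iii). The last assertion follows
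from the support of $\Phi_v$ and from (\ref{eq:freq}), since $m=o(k)$.
\end{proof}

If $\pm v_0$ are the only primitive vectors of length $\ell$, these eigenfunctions
live in a single corridor. For the square lattice we can use symmetry instead. Let
$S_m$ be the $1$-periodic function that equals $\sin(m\pi(x-r)/(1-2r))$ on
$[r,1-r]$ and vanishes on $[-r,r]$.

\begin{mycor}\label{cor:square}
Let $\Lambda=\mathbb Z^2$ and $v_0=(0,1)$, so that $r_\sharp=1/2$, and let $(m,n)$
be good.
\begin{itemize}
\item[(i)] If $m$ is odd, then $S_m(z_1)\sin2\pi nz_2$, once normalized, is within
${\cal O}(n^{-\eps})$ of an eigenfunction of $H_{r,0}$.
\item[(ii)] If $m$ is even, then $S_m(z_1)\sin2\pi nz_2-S_m(z_2)\sin2\pi nz_1$, once
normalized, is within ${\cal O}(n^{-\eps})$ of a Dirichlet eigenfunction of the
planar domain $(-\frac12,\frac12)^2\setminus\overline{D_r}$. This eigenfunction
vanishes on the axes and on the diagonals.
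\end{itemize}
\end{mycor}
\begin{proof}
Both $\Pi$ and $P_V$ commute with the symmetries of the square, so
(\ref{eq:good}) holds in each symmetry class. The function $S_m$ has parity
$(-1)^{m+1}$. For odd $m$, the function in (i) spans the part of $V$ that is even
in $z_1$ and odd in $z_2$. For even $m$, the function in (ii) spans the part that
is odd under all four reflections. So $\Pi$ has rank one in these classes. In the
second class, oddness and periodicity force vanishing on the sides of the square.
\end{proof}

Part (ii) also covers the desymmetrized billiard studied in \cite{ber81,bgs84}.

\subsection{Bloch waves}
Let $\Sigma_r$ be the spectrum of the Dirichlet Laplacian on
$\mathbb R^2\setminus(\Lambda+\overline{D_r})$. By Floquet--Bloch theory
\cite{kuc16}, it is the union over $\theta$ of the spectra of $H_{r,\theta}$.

\begin{mytheorem}\label{thm:bands}
For every lattice of covolume one, and almost every $r\in(0,r_*)$ for which there
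is a corridor, the set $[0,E]\setminus\Sigma_r$ has measure $o(E)$ as
$E\to\infty$.
\end{mytheorem}
\begin{proof}
Let $v_0$ be a shortest vector, and take $m=1$ and $\theta=kv_0/\ell$. Then $v_0$ is
tuned for every real $k>0$. For any other $v\in\cV$, the number
$k|v|-\theta\cdot v$ is a fixed positive multiple of $k$. So for $k\in[K,2K]$
outside a set of measure ${\cal O}(K^{1-\eps})$, the pair $(k,\theta)$ is admissible
and $\dim V=1$. We apply Theorem~\ref{thm:main} and Fubini's theorem, and sum over
$K=2^i$ as before. For almost every $r\in J$, we obtain (\ref{eq:good}) with
$\dim V=1$ on a set $T_K\subset[K,2K]$ of measure $(1-o(1))K$.

Fix such an $r$. For $k\in T_K$ there is an eigenvalue
$\lambda(k)=k^2+{\cal O}(1)$ in $\Sigma_r$, with normalized eigenfunction
$e^{\bi ky}f_k$. Here $f_k$ is periodic and $\|f_k-f\|=o(1)$, where
$f=e^{-\bi ky}\Phi_{v_0}$ depends on neither $k$ nor $y$. We have
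\[
(-\Delta-2\bi k\partial_y+k^2)f_k=\lambda(k)f_k .
\]
Pairing the equations for $k,k'\in T_K$ gives
\[
\big(\lambda(k)-\lambda(k')\big)(f_k,f_{k'})
=(k^2-k'^2)(f_k,f_{k'})+2(k-k')(-\bi\partial_yf_k,f_{k'}).
\]
Since $\|\partial_yf_k\|\lesssim K$ and $\partial_yf=0$, we have
$(\partial_yf_k,f_{k'})=(\partial_yf_k,f_{k'}-f)=o(K)$. Also
$(f_k,f_{k'})=1+o(1)$. Therefore
\[
\lambda(k)-\lambda(k')=(1+o(1))(k^2-k'^2),
\]
uniformly on $T_K$. So the map $\lambda(k)\mapsto k^2$ is well defined and has
Lipschitz constant $1+o(1)$, and $\lambda(T_K)$ has outer measure at least
$(3-o(1))K^2$. This set lies within ${\cal O}(1)$ of $[K^2,4K^2]$. Hence
$[K^2,4K^2]\setminus\Sigma_r$ has measure $o(K^2)$, and we sum over $K=2^i$.
\end{proof}

\begin{myremark}
The proofs do not decide whether a prescribed radius is exceptional. The count in
Theorem~\ref{thm:modes} is a lower bound, and we do not prove a matching upper
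bound. Theorem~\ref{thm:bands} does not assert that the number of gaps is finite.
\end{myremark}

\section{Conclusion}
We have shown that bouncing ball modes exist in the Sinai billiard for every
lattice and almost every radius with an open corridor, and that their counting
function has growth exponent at least $5/8$. A crack hidden in the scatterer, in
the spirit of \cite{lu20}, turned the leakage from a corridor into a small
functional of the normal derivative. The orthogonality relation (\ref{eq:orth})
made it possible to average this functional over the radius. The same estimate,
applied to Bloch waves, showed that the spectral gaps of the periodic array have
density zero.

\appendix
\section{The radial kernel}
We use $Q_l$, $W_l$ and $K_l$ as in the proof of Lemma~\ref{lem:bessel}, and write
$\sinc\,\zeta=\sin\zeta/\zeta$. The kernel $K_l(s,t)$ is holomorphic for
${\rm Re}\,s>0$ and ${\rm Re}\,t>0$.

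\begin{mylemma}\label{lem:ode}
(a) Let $\xi\ge0$ with $\xi|{\rm Im}(s-t)|\lesssim1$. Suppose that
$\nu=|s-t|^2\sup|Q_l-\xi^2|\le1$, the supremum being taken over the segment from
$t$ to $s$. Then
\[
|K_l(s,t)-\sinc(\xi(s-t))|\lesssim\nu .
\]
(b) There is $c'>0$ such that, for $|l|>kr_I+k^{1/2}$ and $t\le s$ in $I$,
\[
1\le K_l(s,t)\lesssim e^{-c'k^{1/4}}\|W_l(\cdot,t)\|_{L^2(t,r_*)}.
\]
\end{mylemma}
\begin{proof}
(a) Let $\zeta=\xi(s-t)$ and $Y(\tau)=W_l(t+\tau(s-t),t)/(s-t)$ for
$0\le\tau\le1$. Then $Y(0)=0$, $Y'(0)=1$, $Y(1)=K_l(s,t)$ and
$|Y''+\zeta^2Y|\le\nu|Y|$. On $[0,1]$ we have
$|\sin(\zeta\tau)/\zeta|\le e^{|{\rm Im}\,\zeta|}\lesssim1$. Duhamel's formula and
Gronwall's inequality give $|Y|\lesssim1$, and then
$|Y(1)-\sinc\,\zeta|\lesssim\nu$.

(b) On $[t,r_I+\frac12k^{-1/2}]$ we have $Q_l\le-\Gamma^2$ with
$\Gamma=ck^{3/4}$, for some $c>0$. So $W=W_l(\cdot,t)$ is nonnegative and convex
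there, which gives $1\le K_l(s,t)\le W'(r_I)$. By comparison,
\[
W(r_I+\tau)\ge W'(r_I)\,\frac{\sinh\Gamma\tau}{\Gamma},\qquad
0\le\tau\le\tfrac12k^{-1/2}.
\]
Squaring and integrating in $\tau$ gives the upper bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{bss97} A. B\"acker, R. Schubert and P. Stifter, On the number of bouncing
ball modes in billiards, J. Phys. A 30 (1997), 6783--6795.
\bibitem{bar06} A. H. Barnett, Asymptotic rate of quantum ergodicity in chaotic
Euclidean billiards, Comm. Pure Appl. Math. 59 (2006).
\bibitem{ber81} M. V. Berry, Quantizing a classically ergodic system: Sinai's
billiard and the KKR method, Ann. Physics 131 (1981).
\bibitem{bogsch04} E. Bogomolny and C. Schmit, Structure of wave functions of
pseudointegrable billiards, Phys. Rev. Lett. 92 (2004), 244102.
\bibitem{bgs84} O. Bohigas, M.-J. Giannoni and C. Schmit, Characterization of
chaotic quantum spectra and universality of level fluctuation laws, Phys. Rev.
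Lett. 52 (1984).
\bibitem{burzwo04} N. Burq and M. Zworski, Geometric control in the presence of a
black box, J. Amer. Math. Soc. 17 (2004).
\bibitem{burzwo05} N. Burq and M. Zworski, Bouncing ball modes and quantum chaos,
SIAM Rev. 47 (2005), 43--49.
\bibitem{has10} A. Hassell, Ergodic billiards that are not quantum unique ergodic,
with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010).
\bibitem{jaf90} S. Jaffard, Contr\^ole interne exact des vibrations d'une plaque
rectangulaire, Portugal. Math. 47 (1990).
\bibitem{kah62} J.-P. Kahane, Pseudo-p\'eriodicit\'e et s\'eries de Fourier
lacunaires, Ann. Sci. \'Ecole Norm. Sup. 79 (1962).
\bibitem{kat76} T. Kato, Perturbation Theory for Linear Operators, 2nd ed.,
Springer, 1976.
\bibitem{kuc16} P. Kuchment, An overview of periodic elliptic operators, Bull.
Amer. Math. Soc. 53 (2016).
\bibitem{liliu26} H. Li and X. Liu, Physical-space scarring in generic Bunimovich
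stadia, arXiv:2606.02426.
\bibitem{lizwo26} Z. Li and M. Zworski, Bouncing-ball modes in ergodic billiards,
arXiv:2609.36501.
\bibitem{lbk12} S. L\"ock, A. B\"acker and R. Ketzmerick, Coupling of bouncing-ball
modes to the chaotic sea and their counting function, Phys. Rev. E 85 (2012),
arXiv:1110.6307.
\bibitem{lu20} W. Lu, Mathematical analysis of wave radiation by a step-like
surface, arXiv:2005.05820.
\bibitem{ocohel88} P. W. O'Connor and E. J. Heller, Quantum localization for a
strongly classically chaotic system, Phys. Rev. Lett. 61 (1988).
\bibitem{par08} L. Parnovski, Bethe--Sommerfeld conjecture, Ann. Henri Poincar\'e 9
(2008).
\bibitem{sin70} Ya. G. Sinai, Dynamical systems with elastic reflections, Russian
Math. Surveys 25 (1970).
\bibitem{versar95} E. Vergini and M. Saraceno, Calculation by scaling of highly
excited states of billiards, Phys. Rev. E 52 (1995).
\bibitem{wei69} L. A. Weinstein, Open Resonators and Open Waveguides, Golem Press,
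1969.
\bibitem{zelzwo96} S. Zelditch and M. Zworski, Ergodicity of eigenfunctions for
ergodic billiards, Comm. Math. Phys. 175 (1996).
\end{thebibliography}
\end{document}
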